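# The Mukai inequality for monotone symplectic manifolds with a Hamiltonian circle action

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caviedes Castro, Pabiniak and Sabatini asked whether a closed monotone symplectic $2n$-manifold of index $k$ satisfies $b_2(k-1)\le n$. We prove this whenever there is a Hamiltonian circle action with an isolated minimum, in particular for all actions with isolated fixed points. If equality holds, the manifold has the rational cohomology ring of $(\mathbb{CP}^{k-1})^{b_2}$. If moreover the fixed points are isolated, its integral cohomology ring, Chern classes and isotropy weights are standard.

## 1. Introduction

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n>0$ which is *monotone*: $c:=c_1(M)=[\omega]$. Put $\rho=b_2(M)$. The *index* $k$ is the largest integer dividing $c$ modulo torsion.

Mukai conjectured that Fano manifolds satisfy $\rho(k-1)\le n$, with equality only for $(\mathbb{CP}^{k-1})^\rho$. Caviedes Castro, Pabiniak and Sabatini [CPS, Questions 1 and 2] asked whether the inequality holds for monotone symplectic manifolds. They also asked this with $k$ replaced by the *pseudoindex*, the least Chern number of an embedded symplectic sphere.

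### Previous results

* For Fano manifolds, a proof of the conjecture and of its pseudoindex version is given in a September 2026 manuscript of OpenAI [OAI]. It uses free rational curves and the positivity of algebraic cycles, which are unavailable in the symplectic category.
* In [CPS] the inequality is deduced from a vanishing hypothesis on a Hilbert polynomial, which is verified for flag varieties.
* For Hamiltonian circle actions with isolated fixed points, Sabatini [Sa] proved $k\le n+1$. Hattori [Ha] treated $k=n+1$ assuming exactly $n+1$ fixed points. Charton [Cha] obtained a homotopy equivalence with $\mathbb{CP}^n$ assuming unimodal Betti numbers and a toric 1-skeleton of pseudoindex $n+1$.
* In November 2026, Holmes [Ho] proved the inequality for Hamiltonian GKM torus actions that either have pseudoindex at least $(n+2)/2$ or have a "special vertex". His results do not need monotonicity.

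### New results

We require only a circle action, and make no assumption on the index or the Betti numbers.

**Theorem A.** *Suppose $M$ has a Hamiltonian circle action whose moment map attains its minimum at a single point. Then there are linearly independent classes $A_1,\dots,A_\rho\in H_2(M)$, each carrying a nonzero genus zero Gromov–Witten invariant, such that*
$$\sum_{j=1}^\rho (c\cdot A_j-1)\le n .$$
*In particular $\rho(k-1)\le n$.*

This covers every monotone manifold with a Hamiltonian torus action with finitely many fixed points, including all monotone GKM spaces.

**Theorem B.** *In the situation of Theorem A, suppose $\rho(k-1)=n$.*

1. *$H^*(M;\mathbb Q)\cong H^*((\mathbb{CP}^{k-1})^\rho;\mathbb Q)$ as graded rings.*
2. *If all fixed points are isolated, there is such an isomorphism over $\mathbb Z$ which preserves the total Chern class. The weights at the fixed points are those of a linear action on $(\mathbb{CP}^{k-1})^\rho$.*

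*In particular, if the fixed points are isolated and $k=n+1$, then $M$ is homotopy equivalent to $\mathbb{CP}^n$.*

We do not determine the diffeomorphism type in the equality case.

**Remark (pseudoindex).** Both theorems also hold for the pseudoindex, because here it equals $k$. Indeed, all Morse–Bott indices of the moment map are even, so $M$ is simply connected and has a spherical class of Chern number $k$. For $n\ge3$, Gromov's h-principle for symplectic immersions [Gr, §3.4.2] and general position represent this class by an embedded symplectic sphere. For $n=2$, $M$ is $\mathbb{CP}^2$ or $S^2\times S^2$, or contains an exceptional sphere [Ka]. For $n=1$, $M=S^2$.

**Remark (some hypothesis is necessary).** By [MR, Su] and passage to finite covers, there are closed spin hyperbolic 6-manifolds $X$ with $b_2(X)\ge6$. The twistor space $Z=\mathbb P(S^+)$ is a monotone symplectic 12-manifold [FP]. It is spin, so its index is even, and $b_2(Z)\ge7$. Thus $Z$ violates the inequality. So does $Z\times S^2$, which has a Hamiltonian circle action.

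### Method

The starting point is the mechanism of Hui Li's paper [Li, Lemma 2.2], which goes back to Kirwan [Ki]: an equivariant class that vanishes below a fixed component is divisible there by the negative Euler class. Li combines this with localization to determine manifolds with two fixed components.

We apply the same two tools to the quantum differential equation. If the equation were degenerate in the direction of a class $D\in H^2$, divisibility would force the lowest fixed components that detect $D$ to have index two. The relevant localization sum then has terms of a single sign, and shift operators turn this into a contradiction (§3). Reduction modulo $p$ shows that the quantum divisors are algebraically independent (§4). The passage from algebraic independence to the inequality is the trace argument of [OAI]; we prove it in §5, with a refinement needed for Theorem B.

## 2. Tools

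Let $\phi$ be the moment map and $y_0$ its minimum, with $\phi(y_0)=0$. Let $\Gamma=H_2(M;\mathbb Z)/\text{torsion}$. We write $q^A$ for the elements of its group ring, and put $\partial_Dq^A=(D\cdot A)q^A$ for $D\in H^2(M;\mathbb Q)$.

### Equivariant cohomology

The ring $H^*_{S^1}(M;\mathbb Q)$ is free over $H^*(BS^1;\mathbb Q)=\mathbb Q[t]$ and reduces to $H^*(M;\mathbb Q)$ at $t=0$. Restriction to the fixed set is injective, and is bijective after inverting $t$ [Ki].

Let $\tilde D$ be the equivariant lift of $D\in H^2(M;\mathbb Q)$ that vanishes at $y_0$. Choose signs so that the weights at $y_0$ are positive and
$$\tilde c|_F=[\omega|_F]+\phi(F)\,t$$
on each fixed component $F$. A weight $w$ then has Euler class $-wt$. For a fixed point $y$, isolated or not, let $[y]$ be its equivariant Poincaré dual. It reduces to the point class $\mathrm{pt}$ at $t=0$.

**Lemma 1** ([Ki]; compare [Li, Lemma 2.2]). *If an equivariant class vanishes on all fixed components strictly below $F$, then its restriction to $F$ is a multiple of the equivariant Euler class of the negative normal bundle of $F$.*

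This holds for every closed Hamiltonian $S^1$-manifold.

### Quantum cohomology

Quantum multiplication by divisors gives commuting operators on $H^*(M;\mathbb Q)[\Gamma]$,
$$X_D=D\cup{}+\sum_{c\cdot A>0}(D\cdot A)\,q^A\,\Phi_A . \tag{1}$$
The sum is finite. The operator $\Phi_A$ is defined by two-point invariants and lowers degree by $2(c\cdot A-1)$; see [MS].

We use the following facts about the equivariant theory [GK, LJ].

**(Q1)** There is a graded product $\alpha*\beta=\alpha\beta+\sum_{c\cdot A>0}q^A\,\alpha*_A\beta$ on $H^*_{S^1}(M;\mathbb Q)[\Gamma]$, which reduces to the usual quantum product at $t=0$. Its multiplication operators are self-adjoint for the equivariant Poincaré pairing.

**(Q2)** The operators $\nabla_D=\hbar\partial_D+\tilde D*$ on $H^*_{S^1}(M;\mathbb Q)[\hbar][\Gamma]$ commute.

**(Q3)** This module has a $\mathbb Q[\hbar][\Gamma]$-linear bijection $\mathbb S$ of even degree, the *shift operator*, such that
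$$\mathbb S\nabla_D=\nabla_D\mathbb S,\qquad \mathbb S\,f(t)=f(t-\hbar)\,\mathbb S .$$

In the symplectic category (Q3) is due to Liebenschutz-Jones [LJ]; see also [GMP, §1]. We normalize it at $y_0$. The operators for the action and for its reverse are mutually inverse, so either sign of the shift is available. By monotonicity and the grading, no completion is needed.

### Quantum Steenrod operations

We quote the following from Seidel–Wilkins [SW, §1], with their odd variable set to zero; see also [Che]. It does not involve the circle action.

**(Q4)** For an odd prime $p$ there is a Frobenius-linear algebra action $b\mapsto Q\Sigma_b$ of mod $p$ quantum cohomology on $H^*(M;\mathbb F_p)[\hbar][\Gamma]$. The operators $Q\Sigma_b$ are $\mathbb F_p[\hbar][\Gamma]$-linear and commute with $\hbar\partial_D+X_D$ for all integral $D$. The operator $Q\Sigma_D$ has degree $2p$, where $|\hbar|=2$ and $|q^A|=2c\cdot A$. It equals $X_D^p$ modulo $\hbar$. It is cup product with $D^p-\hbar^{p-1}D$ plus terms $q^A$ with $c\cdot A>0$.

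## 3. The quantum differential equation is nondegenerate

Put $\Bbbk=\mathbb Q(\hbar)$ and $K=\Bbbk(t)$, and
$$H=H^{\rm even}_{S^1}(M;\Bbbk),\qquad V=H\otimes_{\Bbbk[t]}K=\bigoplus_F H^{\rm even}(F;K).$$
Let a bar denote the substitution $\hbar\mapsto-\hbar$. The pairing $(u,v)=\int_M\bar u\,v$ on $V$ is nondegenerate and Hermitian.

For a vector space $W$, let $W((\Gamma))$ consist of the series $\sum w_Aq^A$ that have finitely many terms with $c\cdot A$ below any given bound. The ring $K((\Gamma))$ is a domain.

The goal of this section is Proposition 6: no nonzero polynomial in the $\nabla_D$, with coefficients in $K$, annihilates $1$.

### 3.1 The fundamental solution

Let $\nabla^0_D=\hbar\partial_D+\tilde D\cup{}$. The next lemma is standard (compare [Gi]).

**Lemma 2.** *There is a series $L=1+\sum_{c\cdot A>0}L_Aq^A$ in $\operatorname{End}(V)((\Gamma))$ such that $L\nabla_D=\nabla_D^0L$ for all $D$. It preserves the pairing, and its coefficients have no pole at $t=0$.*

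*Proof.* For $D=c$ the equation reads
$$(\hbar\, c\cdot A+\operatorname{ad}\tilde c)\,L_A=\sum_{c\cdot B>0}L_{A-B}\circ(\tilde c\,*_B).$$
The eigenvalues of $\operatorname{ad}\tilde c$ lie in $\mathbb Qt$. So for $c\cdot A>0$ the operator on the left is invertible, and remains so at $t=0$. This defines $L$.

The same invertibility shows that a series of endomorphisms vanishes if it commutes with $\nabla_c^0$ and has only terms with $c\cdot A>0$. Apply this to $L\nabla_DL^{-1}-\nabla^0_D$ to get the equation for all $D$.

Both connections satisfy $\hbar\partial_D(u,v)=(u,\nabla_Dv)-(\nabla_Du,v)$. Hence the series $G$ defined by $(L^{-1}u,L^{-1}v)=(u,Gv)$ commutes with $\nabla^0_c$, and so $G-1=0$. ∎

Call a $K$-subspace $\mathcal V\subset V[\Gamma]$ *stable* if every $\nabla_D$ preserves it. Write $\operatorname{span}\mathcal V$ for its span over the fraction field of $K((\Gamma))$, and call the dimension of this span its *rank*. Let $U(\mathcal V)\subset V$ be the $K$-span of all coefficients of the series $Lv$ with $v\in\mathcal V$.

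**Lemma 3.** *If $\mathcal V$ is stable, then $U(\mathcal V)$ is preserved by every $\tilde D\cup{}$, and*
$$L(\operatorname{span}\mathcal V)=\operatorname{span}U(\mathcal V).$$
*The orthogonal complement $\mathcal V^\perp\subset V[\Gamma]$ is stable, and $U(\mathcal V^\perp)=U(\mathcal V)^\perp$. The same statements hold at $t=0$, over $\Bbbk$.*

*Proof.* The operator $\nabla^0_D$ acts on $q^AV$ by $\tilde D+\hbar D\cdot A$. This gives the first claim.

Let $Lv=\sum v_Aq^A$ with $v\in\mathcal V$, and fix $A$. Choose $D$ separating $A$ from the finitely many other exponents $B$ of $Lv$ with $c\cdot B\le c\cdot A$. The spectrum of $\nabla_D^0$ on $q^AV$ is disjoint from its spectra on these $q^BV$. Applying a suitable polynomial in $\nabla^0_D$ therefore gives an element
$$q^A\big(v_A+\text{terms with positive Chern number}\big)$$
of $L\mathcal V$. Doing this for a basis of $U(\mathcal V)$ consisting of coefficients produces $\dim U(\mathcal V)$ elements that are independent over $K((\Gamma))$. This proves the equality of spans.

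The compatibility of $\nabla$ with the pairing shows that $\mathcal V^\perp$ is stable. It has rank complementary to that of $\mathcal V$, and $L$ is an isometry. Hence $U(\mathcal V^\perp)=U(\mathcal V)^\perp$. The proof at $t=0$ is identical. ∎

Define a $K[\Gamma]$-linear map
$$\ell:V[\Gamma]\to K((\Gamma)),\qquad \ell(v)=(Lv)|_{y_0}.$$
It satisfies $\ell\nabla_D=\hbar\partial_D\ell$ and $\ell(1)\ne0$. Put
$$\mathcal N=\ker\ell,\qquad R=U(\mathcal N),\qquad s=L^{-1}[y_0].$$

Since $y_0$ is an isolated minimum, $[y_0]|_{y_0}\neq0$, and $K[y_0]$ is the generalized $0$-eigenspace of $\tilde c$ on $V$. Consequently, for stable $\mathcal V$,
$$\mathcal V\not\subset\mathcal N\iff[y_0]\in U(\mathcal V)\iff s\in\operatorname{span}\mathcal V. \tag{2}$$

### 3.2 Using the shift operator

**Proposition 4.** *For every fixed point $y$, we have $[y]\notin R$.*

*Proof.* *Step 1: $\mathbb S$ preserves $\mathcal N$.* If $\sum w_Aq^A$ is killed by all $\nabla^0_D$, then $w_A=0$ for $A\ne0$, and $\tilde c\,w_0=0$. So the common kernel of the $\nabla_D$ in $V((\Gamma))$ is $Ks$. By (Q3), $\mathbb Ss=\gamma s$ for some $\gamma\in K^\times$. By (2), $\mathcal N$ is the largest stable subspace whose span does not contain $s$. Hence $\mathbb S\mathcal N=\mathcal N$.

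*Step 2: specializing $\mathcal N$.* For an integer $N\ge 0$, let $H_N=H/(t-N\hbar)H$, and let $\mathcal N_N$ be the image of $\mathcal N\cap H[\Gamma]$ in $H_N[\Gamma]$. The operator $\mathbb S$ induces $\Bbbk[\Gamma]$-linear isomorphisms
$$\mathbb S_N:H_N[\Gamma]\to H_{N+1}[\Gamma] \tag{3}$$
which commute with the connections and take $\mathcal N_N$ to $\mathcal N_{N+1}$.

Let $r=\dim R$ be the rank of $\mathcal N$. The quotient $H[\Gamma]/(\mathcal N\cap H[\Gamma])$ is torsion-free over $\Bbbk[t][\Gamma]$. The localization of this ring at $(t-N\hbar)$ is a discrete valuation ring, so over it $\mathcal N\cap H[\Gamma]$ becomes a direct summand. Hence every $\mathcal N_N$ has rank $r$.

*Step 3: specializing $s$.* The coefficients of $s$ satisfy
$$(\hbar\,c\cdot A+\tilde c)\,s_A=-\sum_{c\cdot B>0}\tilde c*_Bs_{A-B}.$$
On $H_N$, the operator on the left has eigenvalues $\hbar(c\cdot A+N\phi(F))$. These are nonzero for $c\cdot A>0$, because $\phi\ge0$. So $s$ is regular at $t=N\hbar$. Its value $s(N)$ is nonzero, since $\int_M[y_0]=1$. The equation $\mathbb Ss=\gamma s$ now shows that $\mathbb S_N\,s(N)$ is a nonzero multiple of $s(N+1)$.

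*Step 4.* Suppose $[y]\in R$. The image $R_0$ of $R\cap H$ in $H_0$ has dimension $r$ and contains $U(\mathcal N_0)$, because $L$ is regular at $t=0$. By Lemma 3 and Step 2, $U(\mathcal N_0)=R_0$.

Both $[y]$ and $[y_0]$ reduce to $\mathrm{pt}$. Hence $\mathrm{pt}\in U(\mathcal N_0)$, and $s(0)\in\operatorname{span}\mathcal N_0$. By Steps 2 and 3, $s(N)\in\operatorname{span}\mathcal N_N$ for all $N\geq0$.

Choose $v_1,\dots,v_r\in\mathcal N\cap H[\Gamma]$ forming a basis of $\operatorname{span}\mathcal N$. Each coefficient of $s\wedge v_1\wedge\dots\wedge v_r$ is rational in $t$ and vanishes at $t=N\hbar$ for all $N\ge0$. So it is zero. Thus $s\in\operatorname{span}\mathcal N$, contradicting (2). ∎

### 3.3 Using Euler class divisibility

**Proposition 5.** *Let $0\ne D\in H^2(M;\mathbb Q)$ and $v\in V[\Gamma]$. If $\nabla_Dv\in\mathcal N$, then $v\in\mathcal N$.*

*Proof.* Suppose the stable subspace $\mathcal V=\{v:\nabla_Dv\in\mathcal N\}$ is not contained in $\mathcal N$. By (2), $[y_0]\in U(\mathcal V)$. Every element of $U(\mathcal V^\perp)=U(\mathcal V)^\perp$ therefore vanishes at $y_0$, so $\mathcal V^\perp\subset\mathcal N$. Thus $U(\mathcal V)^\perp\subset R$, that is, $R^\perp\subset U(\mathcal V)$.

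If $v\in\mathcal V$ and $Lv=\sum v_Aq^A$, then $(\tilde D+\hbar D\cdot A)v_A\in R$. When $D\cdot A\neq0$, this operator is invertible and preserves $R$, so $v_A\in R$. In all cases $\tilde Dv_A\in R$. Hence $\tilde DR^\perp\subset R$, which says that
$$(u,\tilde Du')=0\qquad\text{for all }u,u'\in R^\perp. \tag{4}$$

Let $m>0$ be the lowest level of $\phi$ containing a fixed component on which $\tilde D$ is nonzero. The class $\tilde D$ has degree two. So by Lemma 1, every such component $F$ at level $m$ has exactly one negative weight, and $\tilde D|_F$ is a nonzero rational multiple of its negative Euler class. In particular, the coefficient $a_F$ of $t$ in $\tilde D|_F$ is nonzero.

Fix one of these values $a\ne0$. Let $\mathcal F$ be the set of components at level $m$ with $a_F=a$, and let $2e$ be the largest dimension occurring in $\mathcal F$. The projection $\pi$ of $V$ onto $\bigoplus_{F\in\mathcal F}H^{\rm even}(F;K)$ is a polynomial in $\tilde c$ and $\tilde D$, so it preserves $R^\perp$.

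Let $u\in R^\perp$, and let $u_F\in K$ be its restriction to a point of $F$. Apply (4) with $u'=(\tilde c-mt)^e\pi u$. The localization formula gives
$$0=\frac{at}{(-t)^{n-e}}\sum_{F\in\mathcal F,\ \dim F=2e}\frac{\int_F\omega^e}{w_F}\;\bar u_F\,u_F ,$$
where $w_F$ is the product of the normal weights of $F$. Every $w_F$ in this sum is negative. For real $t$ and purely imaginary $\hbar$, we have $\bar u_Fu_F=|u_F|^2$. Hence every $u_F$ in the sum is zero.

Let $y$ be a point of one of these components. We have shown that $[y]$ is orthogonal to $R^\perp$. So $[y]\in R$, contradicting Proposition 4. ∎

### 3.4 A dimension count

Fix a basis $e_1,\dots,e_\rho$ of $\Gamma$ with dual basis $D_1,\dots,D_\rho$. Write $\partial_i,\nabla_i,X_i$ for the operators attached to $D_i$. The growth arguments here and in §4 are of a kind familiar from holonomic difference modules [LS].

**Proposition 6.** *If $0\ne f\in K[\theta_1,\dots,\theta_\rho]$, then $f(\nabla_1,\dots,\nabla_\rho)1\neq0$.*

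*Proof.* Otherwise the Zariski closure in $K^\rho$ of the set of exponents of $\ell(1)$ is a proper subset. Let $Z$ be one of its irreducible components, of dimension $d<\rho$. Apply to $\ell(1)$ a polynomial in the $\partial_i$ that vanishes on the other components but not on $Z$. The result is a series $\ell(v)$ whose exponents form a dense subset of $Z$.

Let $\Gamma_Z=\{A\in\Gamma:Z+A=Z\}$, and let $b$ be its rank. The space $K[\partial]\,q^A\ell(v)$ is isomorphic to the coordinate ring of $Z+A$, which is a domain. For $A$ in distinct cosets of $\Gamma_Z$, the sum of these spaces is direct. Indeed, a term of a finite relation can be isolated by a polynomial that vanishes on the other translates but not on its own.

It follows that the series
$$g(\partial)\,q^A\ell(v),\qquad \deg g\le N,\quad |A|\le N,$$
span a space of dimension at least a positive constant times $N^{d+\rho-b}$. They all lie in $\ell\big(\bigoplus_{|B|\le CN}q^BV\big)$ for some constant $C$, and this space has dimension $O(N^\rho)$. Hence $d\le b$.

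Since $Z$ is irreducible and contains a translate of $\Gamma_Z\otimes K$, it equals that translate, and $b=d<\rho$. Choose a rational class $D\ne0$ vanishing on $\Gamma_Z$, and an exponent $A$ of $\ell(v)$. Then $\ell(q^{-A}v)\neq0$ and $\ell(\nabla_Dq^{-A}v)=0$. This contradicts Proposition 5. ∎

## 4. Algebraic independence of the quantum divisors

**Proposition 7.** *The non-equivariant operators $X_1,\dots,X_\rho$ are algebraically independent over $\mathbb Q$.*

*Proof.* *Step 1: rational models.* Let $E$ be a field containing $\hbar$. Consider a free $E[\Gamma]$-module of finite rank with a connection $\nabla_1,\dots,\nabla_\rho$. By a *rational model* of it we mean the following data:

* a finite-dimensional vector space $W$ over $E(\theta_1,\dots,\theta_\rho)$;
* commuting $E$-linear bijections $q^{e_i}$ of $W$, with $q^{e_i}f(\theta)=f(\theta-\hbar e_i)\,q^{e_i}$;
* a nonzero $E[\Gamma]$-linear map $\pi$ from the module to $W$, with $\pi\nabla_i=\theta_i\pi$.

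The module $V[\Gamma]$ has a rational model. Let $\theta_i$ act by $\nabla_i$, and put $W=K(\theta)\otimes_{K[\theta]}V[\Gamma]$. The natural map to $W$ is nonzero by Proposition 6. To bound $\dim W$, suppose $v_1,\dots,v_m$ are independent over $K[\theta]$. Then the $m\binom{N+\rho}{\rho}$ elements $\nabla^\alpha v_j$ with $|\alpha|\le N$ are independent over $K$. Their exponents satisfy $|A|\le CN+O(1)$, with $C$ independent of the $v_j$. Letting $N\to\infty$ bounds $m$.

In coordinates, a rational model is a finite list of rational functions: the matrices of the $q^{\pm e_i}$ and the images of a basis of the module. Its axioms amount to finitely many identities among these functions and their $\theta$-translates, together with $\pi\ne0$. We may therefore specialize $t=N\hbar$ for a large integer $N$, and obtain a rational model of $H_N[\Gamma]$.

By (3), $H_0[\Gamma]$ then has a rational model over $\mathbb Q(\hbar)$. Reducing this model in the same way, we find that $H^{\rm even}(M;\mathbb F_p(\hbar))[\Gamma]$ has one for all large primes $p$.

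*Step 2: $p$-curvature.* Work non-equivariantly modulo a large prime $p$. The operators
$$\psi_i=\nabla_i^p-\hbar^{p-1}\nabla_i$$
are $\mathbb F_p[\hbar][\Gamma]$-linear. We claim that $\Xi_i=\psi_i-Q\Sigma_{D_i}$ is nilpotent. This observation is due to Lee and Seidel [Lee, Che]; we recall the proof.

By (Q4), $\Xi_i$ is divisible by $\hbar$, commutes with the connection, and has only terms $q^A$ with $c\cdot A>0$. Let $q^A\Xi_{i,A}$ be a nonzero term with $c\cdot A$ minimal. Then
$$(\hbar\,c\cdot A+\operatorname{ad}c)\,\Xi_{i,A}=0.$$
Since $\operatorname{ad}c$ is nilpotent, $p$ divides $c\cdot A$. So every term $\hbar^jq^A$ of $\Xi_i$ has $j\geq1$ and $c\cdot A\ge p$. As $\Xi_i$ has total degree $2p$, it strictly lowers cohomological degree. This proves the claim.

*Step 3.* Suppose $f(X_1,\dots,X_\rho)=0$ for a nonzero integer polynomial $f$, and take $p$ large. By (Q4), $f(Q\Sigma_{D_1},\dots,Q\Sigma_{D_\rho})=0$. All the $\psi_i$ and $Q\Sigma_{D_j}$ commute, so $f(\psi_1,\dots,\psi_\rho)$ is nilpotent by Step 2.

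The map $\pi$ intertwines this operator with multiplication by
$$f(\theta_1^p-\hbar^{p-1}\theta_1,\ \dots,\ \theta_\rho^p-\hbar^{p-1}\theta_\rho),$$
which is a nonzero element of the field $\mathbb F_p(\hbar,\theta)$. This contradicts $\pi\ne0$. ∎

## 5. Proof of Theorem A

**Proposition 8.** *Given $0\ne C\in\Gamma\otimes\mathbb Q$, there are linearly independent $A_1,\dots,A_\rho$ such that $\Phi_{A_1}\cdots\Phi_{A_\rho}\neq0$, and such that $C,A_2,\dots,A_\rho$ are also linearly independent.*

*Proof.* Work over the algebraic closure of $\mathbb Q(\Gamma)$, to which the derivations $\partial_D$ extend. Write $X_i=gY_ig^{-1}$ with all $Y_i$ upper triangular.

Some joint eigenvalue $\lambda=(\lambda_1,\dots,\lambda_\rho)$ has algebraically independent entries. Otherwise a power of a product of relations, one for each joint eigenvalue, would contradict Proposition 7. By the Jacobian criterion, $\det(\partial_{E_j}\lambda_i)\ne0$ for every basis $E_1,\dots,E_\rho$ of $H^2(M;\mathbb Q)$.

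Let $\Pi$ be the projector onto the generalized eigenspace of $\lambda$, and let $\mu$ be its rank. We claim that
$$\operatorname{tr}\Big(\Pi\sum_{\sigma\in S_\rho}\operatorname{sgn}(\sigma)\,\partial_{E_1}X_{\sigma(1)}\cdots\partial_{E_\rho}X_{\sigma(\rho)}\Big)=\mu\det(\partial_{E_j}\lambda_i). \tag{5}$$

Take anticommuting variables $\eta_i$, and put $\mathbf X=\sum X_i\eta_i$ and $\mathbf Y=\sum Y_i\eta_i$. The left side of (5) is the coefficient of $\eta_1\cdots\eta_\rho$ in $\operatorname{tr}(\Pi\,\partial_{E_1}\mathbf X\cdots\partial_{E_\rho}\mathbf X)$.

Since $\mathbf Y^2=0$, the graded commutator $\delta=[\mathbf Y,\cdot\,]$ is a derivation with $\delta^2=0$ and $\operatorname{tr}\circ\,\delta=0$. It kills $g^{-1}\Pi g$ and every $\partial_E\mathbf Y$. Moreover,
$$g^{-1}(\partial_E\mathbf X)g=\partial_E\mathbf Y-\delta(g^{-1}\partial_Eg).$$
The trace therefore equals $\operatorname{tr}(g^{-1}\Pi g\,\partial_{E_1}\mathbf Y\cdots\partial_{E_\rho}\mathbf Y)$. All matrices in this expression are upper triangular, and (5) follows.

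By (1), the left side of (5) equals
$$\sum_{A_1,\dots,A_\rho}\ \prod_j(E_j\cdot A_j)\ \det(D_i\cdot A_j)\ q^{A_1+\dots+A_\rho}\operatorname{tr}(\Pi\,\Phi_{A_1}\cdots\Phi_{A_\rho}).$$
Choose the basis so that $E_2,\dots,E_\rho$ vanish on $C$, and take the alternating sum over the permutations of these $\rho-1$ classes. The right side of (5) is multiplied by $(\rho-1)!$. On the left, $\prod_{j\geq2}(E_j\cdot A_j)$ becomes $\det(E_i\cdot A_j)_{i,j\ge2}$. Any nonzero term gives the required classes. ∎

The nonzero operator $\Phi_{A_1}\cdots\Phi_{A_\rho}$ lowers degree by $2\sum(c\cdot A_j-1)$, so this number is at most $2n$. Each $c\cdot A_j$ is a positive multiple of $k$. This proves Theorem A. ∎

## 6. Proof of Theorem B

Assume $\rho(k-1)=n$, so that $k\ge2$. All the classes $A_j$ given by Proposition 8 now have Chern number $k$.

Let $c\cdot A=k$, and put $\tilde\Phi_A=k^{-1}\tilde c\,*_A$. The class $A$ is not a sum of two classes of positive Chern number. So the coefficient of $q^A$ in $[\nabla_D,\nabla_c]=0$ gives
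$$\tilde D*_A=(D\cdot A)\tilde\Phi_A,\qquad k[\tilde D,\tilde\Phi_A]=(D\cdot A)[\tilde c,\tilde\Phi_A].$$
Consequently:

$(\ast)$ *If $c\cdot A=k$ and $D\cdot A=0$, then $\tilde\Phi_A$ commutes with $\tilde D\cup{}$, and $\Phi_A$ commutes with $D\cup{}$.*

### 6.1 The rational cohomology ring

Given $C\neq0$, take $A_1,\dots,A_\rho$ from Proposition 8. Let $D\ne0$ vanish on $A_2,\dots,A_\rho$; then $D\cdot C\ne0$.

The operator $\Psi=\Phi_{A_2}\cdots\Phi_{A_\rho}$ commutes with $D$ and takes values in degrees at most $2(k-1)$. Also $\Psi(\mathrm{pt})\neq0$, because $\Phi_{A_1}\Psi$ is nonzero and lowers degree by $2n$. If $D^k\ne0$, then $\mathrm{pt}=D^k\gamma$ for some $\gamma$, and $\Psi(\mathrm{pt})=D^k\Psi(\gamma)=0$ for degree reasons. Hence $D^k=0$.

Since $C$ was arbitrary, the classes with $D^k=0$ span $H^2(M;\mathbb Q)$. From now on, $D_1,\dots,D_\rho$ denotes a basis of such classes.

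For degree reasons, $X_{D_j}^{k-1}1=D_j^{k-1}$. Therefore $X_{D_j}^k$ is the scalar
$$\sum_{c\cdot A=k}(D_j\cdot A)\,\Phi_A(D_j^{k-1})\,q^A .$$
This is nonzero by Proposition 7. Choose an exponent $B_j$ occurring in it, and rescale $D_j$ so that $D_j\cdot B_j=1$. Put $\kappa_j=\Phi_{B_j}(D_j^{k-1})\in\mathbb Q^\times$. The coefficient of $q^{B_j}$ in $X^k_{D_j}$ gives
$$\sum_{a+b=k-1}D_j^a\,\Phi_{B_j}\,D_j^b=\kappa_j\cdot\mathrm{id}. \tag{6}$$

We claim that $D_i\cdot B_j=0$ for $i\ne j$. If not, the nonzero class $D=D_i/(D_i\cdot B_j)-D_j$ commutes with $\Phi_{B_j}$ by $(\ast)$. Then
$$0=\Phi_{B_j}\big((D+D_j)^k\big)=k\kappa_jD,$$
a contradiction. Thus $(D_j)$ and $(B_j)$ are dual bases, and $c=k\sum D_j$.

Multiply the identities (6) together and use $(\ast)$. This expresses the identity of $H^*(M;\mathbb Q)$ as a linear combination of operators $D^\alpha\,\Phi_{B_1}\cdots\Phi_{B_\rho}\,D^\beta$. The middle product takes values in $H^0$. Hence the map
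$$\mathbb Q[D_1,\dots,D_\rho]/(D_1^k,\dots,D_\rho^k)\longrightarrow H^*(M;\mathbb Q)$$
is onto. It is then nonzero on the socle, which is the line in degree $2n$, and so it is injective. This proves part (1).

### 6.2 The fixed points form a grid

Assume from now on that the fixed points are isolated. Put $x_j=\tilde D_j$. The monomials $x^\alpha$ with $0\le\alpha_j<k$ form a $\mathbb Q[t]$-basis of $H^*_{S^1}(M;\mathbb Q)$. This ring is therefore $\mathbb Q[t,x]/(P_1,\dots,P_\rho)$, where $P_j=x_j^k+t(\cdots)$ is homogeneous of degree $k$.

Suppose $P_j$ has degree $e\ge1$ in some $x_i$ with $i\ne j$; note that $e\le k-1$. By $(\ast)$, $\tilde\Phi_{B_i}$ is linear over $t$ and over all $x_l$ with $l\ne i$. It sends $x_i^{k-1}$ to $\kappa_i$ and kills lower powers of $x_i$. Applying it to $x_i^{k-1-e}P_j=0$ gives a nonzero relation of degree $k-e<k$, which is impossible. So $P_j\in\mathbb Q[t,x_j]$.

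Write $x_j|_y=x_j(y)\,t$. By the localization theorem, $P_j|_{t=1}$ has a set $S_j$ of $k$ distinct rational roots, and $y\mapsto(x_j(y))_j$ is a bijection from the fixed set to $S_1\times\dots\times S_\rho$.

Since $\phi(y)=k\sum x_j(y)$, we have $\min S_j=0$. Let $a_j$ be the least positive element of $S_j$. Let $y_j$ be the fixed point with $j$-th coordinate $a_j$ and all other coordinates zero. The class $x_j$ vanishes at all fixed points below $y_j$, so $y_j$ has index two by Lemma 1. As $b_2=\rho$, these are all the points of index two. Let $-w_j$ be the negative weight at $y_j$.

### 6.3 Integrality

We use a standard congruence (compare [Li, Lemma 2.1]). A class in $H^2_{S^1}(M;\mathbb Z)$ takes congruent values modulo $m$ at fixed points in the same component of $M^{\mathbb Z/m}$. This holds because the $\mathbb Z/m$-weight of an equivariant line bundle is locally constant there.

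By Morse theory, $H^*(M;\mathbb Z)$ is torsion-free, and $H^2(M;\mathbb Z)$ has a basis $E_1,\dots,E_\rho$ with the following properties: $\tilde E_j|_{y_j}=w_jt$, and $\tilde E_j$ vanishes at all other fixed points with $\phi\le\phi(y_j)$. Since $\tilde E_j=\sum_l(E_j\cdot B_l)x_l$, the integer matrix $(E_j\cdot B_l)$ is triangular when the $y_j$ are ordered by level. Its diagonal entries are $w_j/a_j$.

The component of $M^{\mathbb Z/w_j}$ through $y_j$ contains a lower fixed point. The congruence for the integral class $\tilde c/k=\sum x_l$ gives $w_j\le a_j$. Hence $w_j=a_j$, and $D_1,\dots,D_\rho$ is a basis of $H^2(M;\mathbb Z)$. In particular the $x_j$ are integral classes.

### 6.4 Weights and Chern classes

Define the *model weights* at $y$ to be the $n$ integers $a-x_j(y)$, for $1\le j\le\rho$ and $a\in S_j\setminus\{x_j(y)\}$. These are the weights of a linear action on $(\mathbb{CP}^{k-1})^\rho$.

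For $m\geq1$, let $\varepsilon^\pm_y(m)$ be the number of model weights at $y$ of sign $\pm$ that are divisible by $m$, minus the corresponding number of true weights. We claim that
$$\varepsilon^\pm_y(m)\ge0. \tag{7}$$
Let $Y$ be the component of $M^{\mathbb Z/m}$ through $y$. Consider the product of the classes $x_j-at$ over all $j$ and all $a\in S_j$ with $a<x_j(y)$ and $a\equiv x_j(y)\pmod m$. It is nonzero at $y$. It vanishes at every lower fixed point of $Y$, since such a point has some smaller coordinate, and all its coordinates are congruent to those of $y$. Lemma 1 applied to $Y$ gives (7) for the minus sign. Reversing the action gives the plus sign.

The sum of the true weights at $y$ and the sum of the model weights at $y$ both have the form $\text{constant}-\phi(y)$. Each adds up to zero over all $y$; for the true weights, this is because each $w$ occurs as often as $-w$ [Ha]. So the two sums agree at every $y$.

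Let $J_r(m)>0$ be Jordan's totient, so that $\sum_{m\mid w}J_r(m)=|w|^r$. The agreement of the two sums says that
$$\sum_mJ_1(m)\,\varepsilon_y^+(m)=\sum_mJ_1(m)\,\varepsilon^-_y(m). \tag{8}$$
Now put
$$\Delta(y)=\sum(\text{model weights})^2-\sum(\text{true weights})^2=\sum_mJ_2(m)\big(\varepsilon_y^+(m)+\varepsilon^-_y(m)\big)\ge0 .$$
We have $\varepsilon^-_y\equiv0$ at $y_0,y_1,\dots,y_\rho$, and $\varepsilon_y^+\equiv0$ at the maximum. By (7) and (8), $\Delta$ vanishes at all these points.

The sum of the squares of the true weights is the restriction of the equivariant class $c_1^2-2c_2$. So $\Delta$ is a polynomial of degree at most two in the coordinates. Its vanishing at $y_0,\dots,y_\rho$ gives
$$\Delta=\sum_j\alpha_j\,x_j(x_j-a_j)+\sum_{j<l}\beta_{jl}\,x_jx_l .$$
Evaluate at points with one nonzero coordinate, and at points whose nonzero coordinates are $a_j$ and $a_l$. This shows that each summand is nonnegative on the grid. Each summand therefore vanishes at the maximum, and hence on the whole grid.

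Thus all $\varepsilon^\pm_y(m)$ are zero. By Möbius inversion, the true weights equal the model weights.

By injectivity of restriction, the equivariant total Chern class is $\prod_j\prod_{a\in S_j}(1+x_j-at)$. So the total Chern class of $M$ is $\prod_j(1+D_j)^k$.

The class $\prod_j\prod_{a\in S_j\setminus\{0\}}(x_j-at)$ restricts to the Euler class at $y_0$ and to zero at the other fixed points. Hence $\int_M\prod_jD_j^{k-1}=1$. The subring $\mathbb Z[D_1,\dots,D_\rho]/(D_1^k,\dots,D_\rho^k)$ thus has finite index in $H^*(M;\mathbb Z)$ and is unimodular for the Poincaré pairing. It is therefore the whole ring. This proves part (2).

Finally, if $k=n+1$, then Theorem A forces $\rho=1$, and equality holds. So $M$ is simply connected with cohomology ring $\mathbb Z[D_1]/(D_1^{n+1})$. The map $M\to\mathbb{CP}^n$ classifying $D_1$ is a homotopy equivalence by Whitehead's theorem. ∎
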